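\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\ubd}{\overline{\dim}_B}
\newcommand{\vep}{\varepsilon}

\title{Dimension of attractors of conformally symplectic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Kaplan--Yorke conjecture, with no genericity assumption, for conformally symplectic flows in dimension four. This class contains the uniformly damped mechanical systems with two degrees of freedom. More generally, we compute the dimension of every ergodic measure of positive entropy of such a flow. We also show that the Hausdorff and box dimensions of every attractor with positive entropy coincide, and we find their value.
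\end{abstract}

\maketitle

\setcounter{tocdepth}{1} \tableofcontents

\section{Introduction}

Kaplan and Yorke~\cite{KY} proposed that the dimension of a strange attractor can be read from its Lyapunov exponents $\lambda_1\geq\dots\geq\lambda_d$, through the number
$$
D_{KY}=k+\frac{\lambda_1+\dots+\lambda_k}{|\lambda_{k+1}|},
$$
where $k$ is the largest index for which the numerator is non-negative. The conjecture, as made precise in~\cite{FKYY,FOY}, says that for typical systems $D_{KY}$ is the dimension of the natural (SRB) measure. Farmer, Ott and Yorke~\cite{FOY} also conjectured that the attractor itself typically has equal Hausdorff and box dimensions.

Ledrappier~\cite{L} proved that $D_{KY}$ is an upper bound for the dimension of the measure. Equality was obtained by Young~\cite{Yo} for surface diffeomorphisms, and by Ledrappier and Young~\cite{LY88} for sufficiently random compositions of diffeomorphisms. For a deterministic system with two different rates of contraction, equality can fail~\cite{KMY}. The positive results in that situation concern mainly skew products and solenoids, under a transversality, genericity or non-degeneracy condition; see~\cite{KMY,T,GH,MPR,R,GPU}. Related results are known for planar self-affine sets~\cite{BHR} and for their non-linear versions~\cite{LPTX}.

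In this paper we prove both conjectures, without exceptions, in a classical family of dissipative systems with two rates of contraction.

\begin{definition}
Let $(M,\omega)$ be a symplectic manifold. A $C^\infty$ vector field $X$, with flow $\phi_t$, is \emph{conformally symplectic with damping $\gamma>0$} if $L_X\omega=-\gamma\omega$. A compact set $A$ is an \emph{attractor} if it has a compact neighborhood $U$ such that $\phi_t(U)\subset U$ for all $t\geq0$ and $A=\bigcap_{t\geq0}\phi_t(U)$.
\end{definition}

Attractors are not assumed to be transitive or hyperbolic, and they may contain singularities. The basic example is
$$
\dot q=p,\qquad \dot p=F-\nabla V(q)-\gamma p,\qquad (q,p)\in\mathbb T^2\times\RR^2,
$$
with $F$ constant, which describes for instance two coupled damped pendula driven by constant torques. It has a global attractor for every potential $V$. Other examples are the skeleta of Liouville domains, where $-X$ is the Liouville field and $\gamma=1$. In dimension four such a skeleton can carry an Anosov flow~\cite{M} or a suspended solenoid~\cite{Hu}. We refer to~\cite{A} for a survey.

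Let $\dim M=4$, and let $\mu$ be a compactly supported ergodic probability with entropy $h_\mu>0$. By Lemma~\ref{l.exponents} below, its exponents are
$$
\chi_\mu>0>-\gamma>-\gamma-\chi_\mu .
$$
We put
$$
\Delta(\mu)=
\begin{cases}
\dfrac{h_\mu}{\gamma}&\text{if } h_\mu\leq\gamma,\\[3mm]
1+\dfrac{h_\mu-\gamma}{\gamma+\chi_\mu}&\text{if } h_\mu\geq\gamma .
\end{cases}
$$
Recall that $\mu$ is \emph{exact dimensional} if $\log\mu(B(x,r))/\log r$ converges almost everywhere, as $r\to0$, to a constant $\dim\mu$.

\begin{main}\label{main.A}
Let $\mu$ be a compactly supported ergodic measure of positive entropy of a conformally symplectic flow in dimension four. Then $\mu$ is exact dimensional and
$$
\dim\mu=\frac{h_\mu}{\chi_\mu}+1+\Delta(\mu).
$$
\end{main}

An \emph{SRB measure} is a compactly supported ergodic measure which has a positive exponent and absolutely continuous conditional measures on unstable manifolds.

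\begin{maincor}\label{main.B}
Every SRB measure of a conformally symplectic flow in dimension four satisfies $\dim\mu=D_{KY}$.
\end{maincor}

We also determine the dimension of the attractor, whether or not it carries an SRB measure.

\begin{main}\label{main.C}
Let $A$ be an attractor of a conformally symplectic flow in dimension four. If $h_{top}(A)>0$, then
$$
\dim_HA=\dim_BA=2+\sup_\mu\Delta(\mu),
$$
where $\mu$ runs over the ergodic measures of positive entropy on $A$. In particular,
$$
\dim_HA=\dim_BA=2+\frac{h_{top}(A)}{\gamma}\qquad\text{if } 0<h_{top}(A)\leq\gamma .
$$
If $h_{top}(A)=0$, then $\ubd A\leq2$.
\end{main}

Thus $A$ has dimension larger than two exactly when its entropy is positive, and larger than three exactly when its entropy exceeds the damping. This threshold appears in the work of Arnaud and Fejoz~\cite{AF}. They deduced from Yomdin's theorem that a smooth closed invariant submanifold with entropy less than $\gamma$ is isotropic.

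Theorem~\ref{main.A} has a counterpart in discrete time. If a diffeomorphism preserves a contact structure $\xi$, the \emph{conformal exponent} of an ergodic measure is its Lyapunov exponent on the line bundle $TM/\xi$.

\begin{main}\label{main.D}
Let $f$ be a $C^\infty$ diffeomorphism of a closed three-manifold which preserves a contact structure. Let $\mu$ be an ergodic measure with positive entropy and conformal exponent $-\gamma<0$. Then $\mu$ has exactly one positive exponent $\chi_\mu$, it is exact dimensional, and $\dim\mu=h_\mu/\chi_\mu+\Delta(\mu)$.
\end{main}

\begin{remark}
Corollary~\ref{main.B} does not extend to higher dimensions. Taking the product with the flow $\dot w=-\gamma w/2$ on $\RR^2$ does not change the dimension of an SRB measure, but it increases $D_{KY}$. We make no claim about typical systems outside the classes above.
\end{remark}

Here is the idea of the proof. By the Ledrappier--Young formula, we must show that the weak stable direction has full dimension as soon as the strong stable direction carries entropy. On a transversal section, the unstable and strong stable curves are Legendrian. Collapse the strong stable curves to points. The contact condition forces the unstable curves through different parts of one strong stable curve to project with different slopes. The projected measure therefore disintegrates along two transverse families of curves. Going forward along one family and back along the other displaces this measure in the weak stable direction while almost preserving it, and this forces full dimension.

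This use of non-commutativity is in the spirit of the high entropy method of Einsiedler and Katok~\cite{EK}. The conclusion resembles the projection theorems of~\cite{BHR,W}, but Hochman's inverse theorem~\cite{Ho} is not needed. The upper bounds in Theorem~\ref{main.C} come from estimating volume growth by entropy, using Yomdin theory.

Section~\ref{s.prelim} recalls the tools and states the intermediate results. Section~\ref{s.growth} contains the entropy argument. Theorems~\ref{main.A} and~\ref{main.D} and Corollary~\ref{main.B} are proved in Section~\ref{s.measures}, and Theorem~\ref{main.C} in Section~\ref{s.attractors}. A regularity lemma for Pesin manifolds is left to Appendix~\ref{s.appendix}.

\section{Preliminary\label{s.prelim}}

\subsection{Exponents and partial dimensions}

We treat two settings together.
\begin{itemize}
\item[(F)] $\mu$ is as in Theorem~\ref{main.A}, $f=\phi_1$, $\lambda=\iota_X\omega$ and $\xi=\ker\lambda$. Then $\lambda(X)=0$ and $\phi_t^*\lambda=e^{-\gamma t}\lambda$. We put $\delta^0=1$.
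\item[(D)] $f$ and $\mu$ are as in Theorem~\ref{main.D}, and $\xi$ is the contact structure. We put $\delta^0=0$.
\end{itemize}
In case (F), $\mu$ is ergodic for all but countably many of the maps $\phi_t$. Rescaling time does not affect our formulas, so we assume that $\mu$ is ergodic for $f$. Only a compact neighborhood of the support of $\mu$, or of the set $U$, plays a role. After cutting off $X$ outside it, we may assume that $M$ is a closed manifold, with $\omega$ defined on this neighborhood. In both cases we embed $M$ in a Euclidean space $\RR^d$ and use the induced metric. We write $h=h_\mu$ and $\chi=\chi_\mu$.

The symmetry in the next lemma is well known; see~\cite{WL}.

\begin{lemma}\label{l.exponents}
The non-zero exponents of $\mu$ are simple and have the form $\chi>0$, $-\gamma$, $-\gamma-\chi$. The exponent $0$ has multiplicity $\delta^0$. The local Pesin curves $W^u_{loc}(x)$ and $W^{ss}_{loc}(x)$, associated with $\chi$ and $-\gamma-\chi$, are everywhere tangent to $\xi$.
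\end{lemma}

\begin{proof}
Ruelle's inequality gives an exponent $\chi>0$. In case (F), the measure $\mu$ does not charge the zeros of $X$, so $X$ contributes the exponent $0$. Since $(f^n)^*\omega=e^{-\gamma n}\omega$ for all $n\in\mathbb Z$, two Oseledets spaces are $\omega$-orthogonal unless their exponents add up to $-\gamma$. This gives the other two exponents. In case (D), the Lie bracket identifies $\Lambda^2\xi$ with $TM/\xi$ equivariantly. So the two exponents in $\xi$ add up to $-\gamma$, and one of them is $\chi$.

A vector tangent to $W^u_{loc}(x)$ shrinks in the past, while its component transverse to $\xi$ would grow at rate $\gamma$. A vector tangent to $W^{ss}_{loc}(x)$ shrinks in the future at a rate larger than $\gamma$, while its transverse component would shrink at rate $\gamma$. Hence both transverse components vanish. In case (F) these components are measured by $\lambda$.
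\end{proof}

Let $W^s(x)$ be the two-dimensional Pesin stable manifold. For $*=u,s,ss$, let $\mu^*_x$ be the conditional measure of $\mu$ on $W^*(x)$. It is a Radon measure defined up to a scalar, and $f_*\mu^*_x$ is proportional to $\mu^*_{f(x)}$. Balls in $W^*(x)$ are denoted by $B^*(x,r)$.

\begin{theorem}[{Ledrappier--Young~\cite[Part II]{LY85}}]\label{t.LY}
There are constants $\delta^u,\delta^s,\delta^{ss}$ such that $\log\mu^*_x(B^*(x,r))/\log r\to\delta^*$ as $r\to0$, for almost every $x$. They satisfy $0\leq\delta^s-\delta^{ss}\leq1$ and
$$
h=\chi\delta^u=(\gamma+\chi)\delta^{ss}+\gamma(\delta^s-\delta^{ss}).
$$
The upper pointwise dimension of $\mu$ is almost everywhere at most $\delta^u+\delta^0+\delta^s$.
\end{theorem}

The next two propositions are proved in Section~\ref{s.measures}. The first is the main step of the paper.

\begin{proposition}\label{p.full}
If $\delta^{ss}>0$, then $\delta^s=\delta^{ss}+1$.
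\end{proposition}

\begin{proposition}\label{p.lower}
The measure $\mu$ is exact dimensional, with $\dim\mu=\delta^u+\delta^0+\delta^s$. In case \textup{(F)}, every attractor $A$ with $\mu(A)=1$ satisfies $\dim_HA\geq2+\delta^s$.
\end{proposition}

In case (D), the first assertion of Proposition~\ref{p.lower} is a special case of~\cite{BPS}.

\subsection{Entropy of random variables\label{ss.shannon}}

For a bounded random variable or vector $Y$, we write $Y_n=\lfloor2^nY\rfloor$, coordinate by coordinate. Shannon entropy in base $2$ is denoted by $H$. For a bounded sequence $(a_n)$, put
$$
\Av_n a_n=\limsup_{N\to\infty}\frac1N\sum_{n=1}^Na_n .
$$

We use the following standard facts; see~\cite{FLR}. If the law of $Y$ has lower pointwise dimension at least $a$ almost everywhere, then $H(Y_n)\geq an-o(n)$. If it has upper pointwise dimension at most $a$ almost everywhere, then $H(Y_n)\leq an+o(n)$. Finally, if $\nu'\ll\nu$, then $\nu'$ and $\nu$ have the same pointwise dimensions at $\nu'$-almost every point.

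\begin{proposition}\label{p.growth}
Let $T,Z$ be bounded real random variables, and let $\sigma^+,\sigma^-$ be random elements of a standard Borel space, all defined on the same standard probability space. Suppose that, for some $L\geq1$ and $\delta\geq0$:
\begin{itemize}
\item[(i)] for each sign, any two sample points with the same value of $\sigma^\pm$ and with $T\leq T'$ satisfy
$$
L^{-1}(T'-T)\leq\pm(Z'-Z)\leq L(T'-T);
$$
\item[(ii)] $H(T_n)$, $H(T_n|\sigma^+)$ and $H(T_n|\sigma^-)$ are all equal to $\delta n+o(n)$;
\item[(iii)] $\Av_n\kappa(n,l)\to0$ as $l\to\infty$, where $\kappa(n,l)=\EE\sum_a\PP(T_{n+l}=a\,|\,T_n)^2$.
\end{itemize}
Then $H(T_n,Z_n)\geq(\delta+1)n-o(n)$.
\end{proposition}

This is proved in Section~\ref{s.growth}. It is an entropy analogue of the following fact from~\cite{ACP}: a planar measure is absolutely continuous if it decomposes into absolutely continuous measures on each of two transverse families of Lipschitz curves.

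\subsection{Yomdin theory}

We need two results of Yomdin. The first is his reparametrization of Bowen balls, applied to the balls around a spanning set.

\begin{theorem}[\cite{Y87,G}, see also~\cite{Bz}]\label{t.Yomdin}
Let $A$ be a compact invariant set of a $C^\infty$ diffeomorphism $f$ of a closed four-manifold $M$, and let $r\geq1$ and $\eta>0$. For all large $n$, the set $A$ is covered by the images of at most $e^{n(h_{top}(A)+\eta)}$ maps $\psi:[0,1]^4\to M$ such that $\|D^i(f^k\circ\psi)\|\leq1$ for $1\leq i\leq r$ and $0\leq k\leq n$.
\end{theorem}

The second is the quantitative Sard theorem.

\begin{theorem}[\cite{Y83}, see also~\cite{YC}]\label{t.Sard}
Let $F:[0,1]^4\to\RR^d$ be a $C^r$ map with $\|D^rF\|\leq1$. Let $E$ be the set where the singular values of $DF$, in decreasing order, are bounded by $a_1\geq\dots\geq a_4$. For $0<\rho\leq1$, the set $F(E)$ is covered by at most
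$$
C(r,d)\,\rho^{-4/r}\sum_{i=0}^4a_1\cdots a_i\,\rho^{-i}
$$
balls of radius $\rho$.
\end{theorem}

Now let $A$ and $U$ be an attractor as in Theorem~\ref{main.C} and its neighborhood. For $0\leq s\leq1$, let $P(s)$ be the supremum of $0$ and of the numbers $h_\mu-s\chi_\mu$, where $\mu$ runs over the ergodic measures of positive entropy on $A$. The following bounds are proved in Section~\ref{s.attractors}.

\begin{proposition}\label{p.upper1}
$\ubd A\leq2+h_{top}(A)/\gamma$.
\end{proposition}

\begin{proposition}\label{p.upper2}
If $0\leq s\leq1$ and $P(s)\leq(1+s)\gamma$, then $\ubd A\leq3+s$.
\end{proposition}

\section{Growth of entropy\label{s.growth}}

We first show that a measure which survives a small displacement in one direction has almost maximal entropy on the scales just above that displacement. Put $c_L=\log_2(4L^2)$.

\begin{lemma}\label{l.shift}
Let $l\geq1$ and $k>l+c_L$. Let $Y^0$ and $Y^1$ have the same law as a bounded random variable $Y$. Suppose that
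\begin{equation}\label{e.step}
2^{1-n-l}L^{-1}\leq Y^1-Y^0\leq2^{1-n}L
\end{equation}
with probability at least $1-\eta$. Then $H(Y_n|Y_{n-k})\geq(k-l-c_L)(1-2^k\eta)$.
\end{lemma}

\begin{proof}
Extend $(Y^0,Y^1)$ to a stationary Markov chain $(Y^j)_{0\leq j<2^k}$. Let $J$ be a uniform index independent of the chain. Then $Y^J$ has the law of $Y$, so we may take $Y=Y^J$.

With probability at least $1-2^k\eta$, all steps of the chain satisfy~\eqref{e.step}. Condition on such a path. Each value of $Y_n$ is then taken for at most $2^{l-1}L+1\leq2^lL$ indices, and $Y_{n-k}$ takes at most $2L+2\leq4L$ values. So the conditional entropy of $Y_n$ given $Y_{n-k}$ and this path is at least $k-l-c_L$. The lemma follows, since conditioning on the path does not increase entropy.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.growth}]
Fix $l\geq1$ and $k>l+c_L$.

\emph{Step 1: the digits of $T$ are almost independent of $\sigma^\pm$.}
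By (ii), $J^\pm_n=H(T_n)-H(T_n|\sigma^\pm)$ is $o(n)$. The mutual information of $T_{n+l}$ and $\sigma^\pm$ given $T_n$ equals $I^\pm_n=J^\pm_{n+l}-J^\pm_n\geq0$. Hence $\Av_nI^\pm_n=0$.

Let $a$ be a value of $T_{n+l}$ of positive probability, and let $b$ be the corresponding value of $T_n$. Consider the total variation distance between the laws of $\sigma^\pm$ given $T_{n+l}=a$ and given $T_n=b$. Let $\vep(a)$ be the sum of these distances over the two signs, and put $\vep_n=\EE\,\vep(T_{n+l})$. The inequalities of Pinsker and Jensen give $\vep_n\leq(I_n^+)^{1/2}+(I_n^-)^{1/2}$. Thus
\begin{equation}\label{e.indep}
\Av_n\vep_n=0 .
\end{equation}

\emph{Step 2: a displacement which almost preserves the law of $Z$.}
Call a value $b$ of $T_n$ \emph{good} if all the numbers $p_a=\PP(T_{n+l}=a\,|\,T_n=b)$ are at most $1/6$. The probability that $T_n$ is not good is at most $36\kappa(n,l)$.

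Let $b$ be good and $p_a>0$. The values $a'$ with $|a'-a|\geq2$ carry conditional mass at least $1/2$, so one of them has $p_{a'}\geq2^{-l-1}$. For this $a'$,
\begin{equation}\label{e.partner}
\vep(a')\leq2^{l+1}\sum_cp_c\,\vep(c).
\end{equation}
For each sign, couple the conditional probabilities given $T_{n+l}=a$ and given $T_{n+l}=a'$ so that the two values of $\sigma^\pm$ agree with the largest possible probability. The two failure probabilities add up to at most $\vep(a)+\vep(a')$.

In both couplings $2^{-n-l}\leq|T'-T|\leq2^{-n}$, and $T'-T$ has the sign of $a'-a$. When the values of $\sigma^\pm$ agree, (i) gives $2^{-n-l}L^{-1}\leq|Z'-Z|\leq2^{-n}L$, and $Z'-Z$ has opposite signs in the two couplings. Glue the couplings along $Z'$. We obtain two variables, each distributed as $Z$ given $T_{n+l}=a$. In a suitable order, they satisfy~\eqref{e.step} with probability at least $1-\vep(a)-\vep(a')$.

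Apply Lemma~\ref{l.shift} and average over $a$, using~\eqref{e.partner}. This gives
\begin{equation}\label{e.gain}
H(Z_n|Z_{n-k},T_{n+l})\geq(k-l-c_L)\big(1-36\kappa(n,l)-2^{k+l+2}\vep_n\big).
\end{equation}

\emph{Step 3: summing over scales.}
Put $H_n=H(T_n,Z_n)$. By (i), once $\sigma^+$ and $T_{n-k}$ are given, $Z_{n-k}$ takes at most $L+2\leq2^{c_L}$ values. Therefore
\begin{align*}
H_n-H_{n-k}&=H(T_n|T_{n-k},Z_{n-k})+H(Z_n|Z_{n-k},T_n)\\
&\geq H(T_n|\sigma^+)-H(T_{n-k}|\sigma^+)-c_L+H(Z_n|Z_{n-k},T_{n+l}).
\end{align*}
Sum over $k\leq n\leq N$. The left sides add up to at most $kH_N$. By (ii), \eqref{e.indep} and~\eqref{e.gain},
$$
\liminf_{N\to\infty}\frac{H_N}{N}\geq\delta-\frac{c_L}{k}+\frac{k-l-c_L}{k}\big(1-36\Av_n\kappa(n,l)\big).
$$
Let $k\to\infty$, and then let $l\to\infty$ using (iii).
\end{proof}

\section{Dimension of measures\label{s.measures}}

We first deduce the results on measures from Propositions~\ref{p.full} and~\ref{p.lower}. The rest of the section proves these two propositions.

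\subsection{Proof of Theorems~\ref{main.A} and~\ref{main.D} and Corollary~\ref{main.B}}

\begin{proof}
If $\delta^{ss}=0$, Theorem~\ref{t.LY} gives $\delta^s=h/\gamma\leq1$. If $\delta^{ss}>0$, Proposition~\ref{p.full} gives $\delta^s=1+\delta^{ss}$, and so $h=\gamma+(\gamma+\chi)\delta^{ss}>\gamma$. In both cases
\begin{equation}\label{e.deltas}
\delta^s=\Delta(\mu).
\end{equation}
Since $\delta^u=h/\chi$, Theorems~\ref{main.A} and~\ref{main.D} follow from Proposition~\ref{p.lower}.

An SRB measure satisfies Pesin's entropy formula~\cite{LY85}. So it has positive entropy, and $h=\chi$. Its dimension is therefore $2+\chi/\gamma$ if $\chi\leq\gamma$, and $3+(\chi-\gamma)/(\chi+\gamma)$ otherwise. This is $D_{KY}$ for the exponents $\chi,0,-\gamma,-\gamma-\chi$.
\end{proof}

\subsection{Local coordinates\label{ss.coordinates}}

Fix a compact Pesin block $\Lambda$ of positive measure on which the local manifolds $W^*_{loc}(x)$ vary continuously in the $C^1$ topology. Fix a point $x_0$ in the support of $\mu|_\Lambda$.

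In case (D), let $\pi=(q,p,z)$ be a Darboux chart centered at $x_0$, so that $\xi=\ker(dz-p\,dq)$. In case (F), take a small section $\Sigma$ through $x_0$ transverse to $X$. Since $\lambda\wedge d\lambda=-\frac\gamma2\iota_X\omega^2$, the restriction of $\lambda$ to $\Sigma$ is a contact form. Let $\pi=(q,p,z)$ be the projection of a flow box onto $\Sigma$, followed by a Darboux chart.

In both cases $D\pi$ sends $\xi$ into $\ker(dz-p\,dq)$, and near $x_0$ the map $\pi$ embeds each of the local manifolds. Linear area preserving maps of the $(q,p)$-plane lift to contact maps fixing the origin. So we may assume that $D\pi$ sends $E^u(x_0)$ to the $p$-axis and $E^{ss}(x_0)$ to the $q$-axis.

\begin{lemma}\label{l.Lipschitz}
There are a neighborhood $\mathcal N$ of $x_0$ and a constant $K$ with the following property. Let $*\in\{u,s\}$ and $x,x'\in\Lambda\cap\mathcal N$. Then the angle between the tangent space of $\pi(W^*_{loc}(x)\cap\mathcal N)$ at a point $y$ and that of $\pi(W^*_{loc}(x')\cap\mathcal N)$ at a point $y'$ is at most $K|y-y'|$.
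\end{lemma}

The proof is in Appendix~\ref{s.appendix}. We enlarge $K\geq1$, then choose $\rho_0>0$ small with $e^{2K\rho_0}\leq2$, and finally let $R$ be the intersection of $\Lambda$ with a very small closed ball around $x_0$. Then $\mu(R)>0$, and the following hold for $x,x'\in R$.
\begin{itemize}
\item $|\pi(x)|\leq\rho_0/10$.
\item The projection of $W^s_{loc}(x)$ contains a graph $p=\Psi_x(q,z)$ through $\pi(x)$, defined for $|q|,|z|\leq\rho_0$. At every point of this square,
$$
|\Psi_x|\leq\tfrac12,\qquad|\nabla\Psi_x|\leq K,\qquad|\nabla\Psi_x-\nabla\Psi_{x'}|\leq K|\Psi_x-\Psi_{x'}|.
$$
\item The projection of $W^u_{loc}(x)$ contains a graph $(q,z)=\Gamma_x(p)$ through $\pi(x)$, defined for $|p|\leq\rho_0$. At every point of this interval,
$$
|\Gamma_x'|\leq\tfrac1{2K},\qquad|\Gamma_x'-\Gamma_{x'}'|\leq K|\Gamma_x-\Gamma_{x'}|.
$$
\end{itemize}
For $*=u,s,ss$, we call the sets $R\cap W^*_{loc}(x)$ the \emph{$*$-plaques}. They form a measurable partition $\mathcal P^*$ of $R$. The conditional measures of $\mu|_R$ on it are the normalized restrictions of the measures $\mu^*_x$.

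Put $T(x)=\Psi_x(0,0)$. This function is constant on $s$-plaques. Let $S_x$ be the solution of
$$
S'(q)=\Psi_x(q,S(q)),\qquad S(q(x))=z(x).
$$
It is defined for $|q|\leq\rho_0$, because $|\Psi_x|\leq1/2$. By Lemma~\ref{l.exponents}, the projection of $W^{ss}_{loc}(x)$ is a Legendrian curve in the graph of $\Psi_x$. It is therefore parametrized by $q\mapsto(q,S_x'(q),S_x(q))$. Hence $S_x$ depends only on the $ss$-plaque of $x$, and $q$ is bi-Lipschitz on each $ss$-plaque.

The contact condition produces the twist in part (c) below.

\begin{lemma}\label{l.twist}
Fix $|q_*|\leq\rho_0$ and $\beta>0$. Put $Z(x)=S_x(q_*)$ and
$$
R_+=\{x\in R: q(x)\leq q_*-\beta\},\qquad R_-=\{x\in R: q(x)\geq q_*+\beta\}.
$$
\begin{itemize}
\item[(a)] $T(x)$ and $Z(x)$ are Lipschitz functions of $\pi(x)$.
\item[(b)] $T$ is bi-Lipschitz on $u$-plaques, with uniform constants.
\item[(c)] There are $L\geq1$ and $\tau_0>0$ with the following property. If $x,x'\in R_\pm$ lie in the same $u$-plaque and $\tau=T(x')-T(x)\in[0,\tau_0]$, then
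$$
L^{-1}\tau\leq\pm(Z(x')-Z(x))\leq L\tau .
$$
\end{itemize}
\end{lemma}

\begin{proof}
Let $x,x'\in R$ with $\tau=T(x')-T(x)\geq0$. Write $\pi(x)=(q,p,z)$ and $\pi(x')=(q',p',z')$. Gronwall's inequality along the segments from the origin gives
\begin{equation}\label{e.gap}
\tau/2\leq\Psi_{x'}-\Psi_x\leq2\tau
\end{equation}
on the whole square. At $(q',z')$ the middle term equals
$$
(p'-p)-\big(\Psi_x(q',z')-\Psi_x(q,z)\big).
$$
So $T$ is Lipschitz. If $x$ and $x'$ are in the same $u$-plaque, the second bracket is at most $|p'-p|/2$ in absolute value. Then $|p'-p|\leq4\tau$, which proves (b).

By~\eqref{e.gap}, the function $\Theta=S_{x'}-S_x$ solves an equation $\Theta'=b\Theta+\theta$ with $|b|\leq K$ and $\tau/2\leq\theta\leq2\tau$. Hence
\begin{equation}\label{e.ode}
Z(x')-Z(x)=e^{\int_{q'}^{q_*}b}\,\Theta(q')+\int_{q'}^{q_*}e^{\int_u^{q_*}b}\,\theta(u)\,du .
\end{equation}
Both exponentials lie in $[1/2,2]$. Since $\Theta(q')=z'-S_x(q')$ is at most $2|\pi(x)-\pi(x')|$ in absolute value, we get (a).

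Suppose again that $x$ and $x'$ are in the same $u$-plaque. The projected unstable arc between them is Legendrian and has length $O(\tau)$. Writing $(\tilde q,\tilde p,\tilde z)$ for a point of this arc, we have
$$
\Theta(q')=(z'-z)-\big(S_x(q')-S_x(q)\big)=\int\big(\tilde p-S_x'(\tilde q)\big)\,d\tilde q .
$$
The integrand is uniformly Lipschitz and vanishes at $\pi(x)$. So $\Theta(q')=O(\tau^2)$. If $x'\in R_\pm$, the integral in~\eqref{e.ode} has sign $\pm$, and its absolute value is between $\beta\tau/4$ and $8\rho_0\tau$. This proves (c).
\end{proof}

\begin{lemma}\label{l.entropies}
Let $\nu\ll\mu|_R$ be a probability, and regard $T$ and $Z$ as random variables on $(R,\nu)$. Then $H(T_n)$ and $H(T_n|\mathcal P^u)$ are both equal to $\delta^un+o(n)$, and
$$
H(T_n,Z_n)\leq(\delta^u+\delta^s-\delta^{ss})n+o(n).
$$
\end{lemma}

\begin{proof}
In case (F), the restriction of $\mu$ to the flow box is the product of a measure on $\Sigma$ with Lebesgue measure in time. So in both cases Theorem~\ref{t.LY} and the facts in Subsection~\ref{ss.shannon} give
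$$
H(\pi_n)\leq(\delta^u+\delta^s)n+o(n).
$$
The conditional measures of $\nu$ on $*$-plaques are absolutely continuous with respect to $\mu^*_x$, so they have pointwise dimension $\delta^*$. By Fatou's lemma, up to errors $o(n)$,
$$
H(T_n|\mathcal P^u)\geq\delta^un,\qquad H(\pi_n|\mathcal P^s)\geq\delta^sn,\qquad H(q_n|\mathcal P^{ss})\geq\delta^{ss}n .
$$
Now $T$ is constant on $s$-plaques and $(T,Z)$ is constant on $ss$-plaques. Together with Lemma~\ref{l.twist}(a), this gives
\begin{gather*}
H(T_n)+H(\pi_n|\mathcal P^s)\leq H(T_n,\pi_n)\leq H(\pi_n)+O(1),\\
H(T_n,Z_n)+H(q_n|\mathcal P^{ss})\leq H(T_n,Z_n,q_n)\leq H(\pi_n)+O(1).
\end{gather*}
The lemma follows, since $H(T_n|\mathcal P^u)\leq H(T_n)$.
\end{proof}

\subsection{Non-concentration on unstable curves}

\begin{lemma}\label{l.spread}
For every $\eta>0$ there is $\theta>0$ such that, for almost every $x$, the inequality
$$
\mu^u_x(B^u(x,\theta2^{-n}))\leq\eta\,\mu^u_x(B^u(x,2^{-n}))
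$$
holds for all $n$ outside a set of upper density at most $\eta$.
\end{lemma}

\begin{proof}
Let $b\geq2$ bound $\|Df\|$. For $r_0>0$ and $\theta\in(0,1)$, let $G$ be the set of points $y$ with the following two properties:
\begin{itemize}
\item for every $k\geq0$, the derivative of $f^{-k}$ along $B^u(y,2br_0)$ varies by a factor at most $2$;
\item $\mu^u_y(B^u(y,2b\theta r_0))\leq\eta\,\mu^u_y(B^u(y,r_0/2))$.
\end{itemize}
Backward iterates have bounded distortion on local unstable curves, and $\mu^u_y$ has no atom at $y$ because $\delta^u>0$. Choosing $r_0$ and then $\theta$ small, we make $\mu(G)$ as close to $1$ as we wish.

For large $n$, let $k(n)$ be the first $k$ such that $2^{-n}\|Df^k|_{E^u(x)}\|\geq r_0$. This quantity is then at most $br_0$. Suppose that $y=f^{k(n)}(x)\in G$. Then
$$
f^{k(n)}B^u(x,\theta2^{-n})\subset B^u(y,2b\theta r_0),\qquad f^{k(n)}B^u(x,2^{-n})\supset B^u(y,r_0/2).
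$$
So the required inequality holds, by equivariance of the conditional measures.

Each $k$ equals $k(n)$ for at most $\log_2b+1$ values of $n$, and $k(n)/n\to(\log2)/\chi$. By the ergodic theorem, the remaining $n$ have upper density at most
$$
(\log_2b+1)\,\frac{\log2}{\chi}\,(1-\mu(G)),
$$
which we may assume to be less than $\eta$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.full}}

\begin{proof}
Since $\delta^{ss}>0$, the conditional measures on $ss$-plaques have no atoms. Let $w_\pm(x)$ be the conditional mass of $R_\pm$ in the $ss$-plaque of $x$. For suitable rational $q_*$ and $\beta$, the function $w=\min(w_+,w_-)$ is positive on a set of positive measure. Choose an interval $I$ of length $\tau_0$ such that $c=\int_{\{T\in I\}}w\,d\mu>0$, and put
$$
\nu_\pm=\frac{w}{c\,w_\pm}\,\mu|_{R_\pm\cap\{T\in I\}} .
$$
These are probabilities, and they induce the same measure on the space of $ss$-plaques. In particular $(T,Z)$ has the same law under $\nu_+$ and $\nu_-$.

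Take their relatively independent joining over $(T,Z)$. Let $\sigma^+$ and $\sigma^-$ be the $u$-plaques of the two coordinates. Hypotheses (i) and (ii) of Proposition~\ref{p.growth} hold with $\delta=\delta^u$, by Lemmas~\ref{l.twist} and~\ref{l.entropies}.

We check (iii). Adding a constant to $T$ changes none of the above. By Fubini's theorem and Borel's theorem on normal numbers, we may thus assume that the sequence $2^nT(x)$ is equidistributed modulo $1$ for $\nu_+$-almost every $x$. Let $\nu_x$ be the conditional measure of $\nu_+$ on the $u$-plaque of $x$. Let $I_n(x)$ be the part of this plaque where $T_n=T_n(x)$. By Jensen's inequality,
\begin{equation}\label{e.kappa}
\kappa(n,l)\leq\EE\sum_a\PP(T_{n+l}=a\,|\,T_n,\sigma^+)^2=\int\frac{\nu_x(I_{n+l}(x))}{\nu_x(I_n(x))}\,d\nu_+(x).
\end{equation}

Fix $\eta>0$ and take $\theta$ from Lemma~\ref{l.spread}. For $n$ outside a set of density $2\eta$, the number $2^nT(x)$ is at distance at least $\eta$ from $\mathbb Z$. By Lemma~\ref{l.twist}(b), there is $j=j(\eta)$ such that, for these $n$, the set $I_n(x)$ contains the trace of $B^u(x,2^{-n-j})$ on the plaque. If $l$ is large, independently of $x$ and $n$, we also have $I_{n+l}(x)\subset B^u(x,\theta2^{-n-j})$.

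For $\nu_+$-almost every $x$, the ratio $\nu_x(B^u(x,r))/\mu^u_x(B^u(x,r))$ has a positive finite limit as $r\to0$. So Lemma~\ref{l.spread} shows that $\Av_n$ of the integrand in~\eqref{e.kappa} is at most $4\eta$. The integrand is bounded by $1$, so Fatou's lemma gives $\Av_n\kappa(n,l)\leq4\eta$ for all large $l$. This is (iii).

Proposition~\ref{p.growth} and Lemma~\ref{l.entropies} now give $\delta^u+1\leq\delta^u+\delta^s-\delta^{ss}$. The opposite inequality is part of Theorem~\ref{t.LY}.
\end{proof}

\subsection{Proof of Proposition~\ref{p.lower}}

\begin{proof}
Let $E\subset\pi(R)$ be a compact set such that $R'=R\cap\pi^{-1}(E)$ has positive measure. Regard $T$ as a Lipschitz function on $E$. For almost every $x\in R'$, the set $R'$ has positive conditional measure in the $s$-plaque of $x$. So the level set $E\cap\{T=T(x)\}$ has Hausdorff dimension at least $\delta^s$. These points $x$ have positive conditional measure in some typical $u$-plaque. By Lemma~\ref{l.twist}(b), the corresponding values $T(x)$ form a set of dimension at least $\delta^u$. Eilenberg's inequality~\cite[2.10.25]{Fe} gives $\dim_HE\geq\delta^u+\delta^s$.

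It follows that $\pi_*(\mu|_R)$ has lower pointwise dimension at least $\delta^u+\delta^s$ almost everywhere. Hence $\mu$ has lower pointwise dimension at least $\delta^u+\delta^0+\delta^s$ on a set of positive measure, and so almost everywhere, by ergodicity. With Theorem~\ref{t.LY}, this proves the first assertion.

For the second, take an $s$-plaque $P$ with $\dim_HP\geq\delta^s$. Let $x,x'\in P$, with $(q,z)$-coordinates $w,w'$ and $p$-coordinates $p,p'$. Then $|p-p'|\leq K|w-w'|$, and so
$$
|\Gamma_x(p')-\Gamma_{x'}(p')|\geq|w-w'|-\frac{|p-p'|}{2K}\geq\frac{|w-w'|}{2}.
$$
By Gronwall's inequality, $|\Gamma_x-\Gamma_{x'}|\geq|w-w'|/4$ on all of $[-\rho_0,\rho_0]$. Hence the union of the graphs of $\Gamma_x$, $x\in P$, admits a Lipschitz map onto $P\times[-\rho_0,\rho_0]$. Its dimension is therefore at least $\delta^s+1$. An attractor contains the unstable manifolds of its points and is invariant under the flow. So $\dim_HA\geq\delta^s+2$.
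\end{proof}

\section{Dimension of attractors\label{s.attractors}}

In this section $A$ is an attractor as in Theorem~\ref{main.C}, $U$ is its neighborhood and $f=\phi_1$. Volume on $U$ is measured by $\omega^2$, so $\phi_t$ multiplies it by $e^{-2\gamma t}$. Higher derivatives are computed in $\RR^d$. For this purpose, maps defined on $M$ are extended to a tubular neighborhood by the nearest point projection.

\subsection{Proof of Theorem~\ref{main.C}}

\begin{proof}
If $h_{top}(A)=0$, we apply Proposition~\ref{p.upper1}. Suppose that $h_{top}(A)>0$. Proposition~\ref{p.lower} and~\eqref{e.deltas} give $\dim_HA\geq2+\sup\Delta(\mu)$. It remains to bound $\ubd A$ by the same number.

If $h_{top}(A)\leq\gamma$, the variational principle gives $\sup\Delta(\mu)=h_{top}(A)/\gamma$, and Proposition~\ref{p.upper1} applies.

If $h_{top}(A)>\gamma$, write $\sup\Delta(\mu)=1+s$. Then $s>0$, and $s\leq1$ by Ruelle's inequality $h_\mu\leq\chi_\mu$. The bound $\Delta(\mu)\leq1+s$ implies $h_\mu-s\chi_\mu\leq(1+s)\gamma$. So $P(s)\leq(1+s)\gamma$, and Proposition~\ref{p.upper2} applies.
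\end{proof}

\subsection{Proof of Proposition~\ref{p.upper1}}

\begin{proof}
Fix $r$ and $\eta$, let $n$ be large, and put $\rho=e^{-\gamma n}$. Take the maps $\psi$ of Theorem~\ref{t.Yomdin}. After a subdivision independent of $n$, and after discarding the pieces which miss $A$, we may assume that their images lie in $U$.

The map $F=f^n\circ\psi$ satisfies $|F^*\omega|=\rho|\psi^*\omega|\leq C\rho$. On a four-dimensional symplectic vector space, every $3$-form is the product of $\omega$ with a $1$-form, and every $4$-form is a multiple of $\omega^2$. So the singular values $s_1\geq\dots\geq s_4$ of $DF$ satisfy, at every point,
$$
s_2\leq s_1\leq1,\qquad s_1s_2s_3\leq C\rho,\qquad s_1s_2s_3s_4\leq C\rho^2 .
$$
Let $a_i$ be the smallest number of the form $2^j\rho$, $j\geq0$, which is at least $s_i$. There are $O(n^4)$ possibilities for $(a_1,\dots,a_4)$, and
$$
a_1\cdots a_i\,\rho^{-i}\leq16\max_{0\leq j\leq i}s_1\cdots s_j\,\rho^{-j}\leq C\rho^{-2}.
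$$
By Theorem~\ref{t.Sard}, the set $A=f^n(A)$ is covered by $Cn^4e^{n(h_{top}(A)+\eta)}\rho^{-2-4/r}$ balls of radius $\rho$. Let $n\to\infty$, then $r\to\infty$ and $\eta\to0$.
\end{proof}

\subsection{Moments of the derivative}

Proposition~\ref{p.upper2} rests on the following estimate.

\begin{proposition}\label{p.moments}
For $0\leq s\leq1$,
$$
\limsup_{t\to\infty}\frac1t\log\int_U\|D\phi_t\|^{1-s}\,d\vol\leq P(s).
$$
\end{proposition}

The difficulty is that the derivative along an orbit segment may be much smaller than the exponent of its empirical measure predicts. To deal with it, we record the position of an orbit only at the times when its derivative sets a new record. That the other times contribute no entropy is an idea of Buzzi, Crovisier and Sarig~\cite{BCS} and of Burguet~\cite{Bu}, who used it for surface diffeomorphisms.

Fix integers $r,m\geq1$ and put $g=\phi_m$. We have $\|Dg\|\leq L$ on $M$, where $L=e^{c_0m}$ and $c_0>0$ depends only on the flow. Given $\vep\in(0,1)$, call a curve $c:[0,1]\to M$ \emph{small} if $\|c^{(i)}\|\leq\vep$ for $1\leq i\leq r+1$. A curve defined on a subinterval is small if its affine reparametrization by $[0,1]$ is small. Below, $C_r$ denotes constants which depend only on $r$ and $d$.

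\begin{lemma}\label{l.onestep}
If $\vep$ is small enough in terms of $r$ and $g$, the following holds. Let $c$ be a small curve and let $B\subset\RR^d$ be a closed ball of radius $\vep$. Then each of the sets
$$
\{t: g(c(t))\in B\}\qquad\text{and}\qquad\{t:|(g\circ c)'(t)|\leq\vep\}
$$
is covered by at most $C_rL^{1/r}$ subintervals of $[0,1]$ on which $g\circ c$ is small.
\end{lemma}

\begin{proof}
The chain rule gives $\|(g\circ c)^{(r+1)}\|\leq L\vep+O(\vep^2)\leq2L\vep$. Cut $[0,1]$ into $\lceil(2L)^{1/r}\rceil$ equal intervals. On each of them, the reparametrized curve $\tilde c$ obtained from $g\circ c$ has $\|\tilde c^{(r+1)}\|\leq\vep$. So $\tilde c$ and $\tilde c'$ are within $\vep$ of $Q$ and $Q'$, where $Q$ is a Taylor polynomial of degree $r$.

Let $y$ be the center of $B$. Our two sets are contained in $\{|Q-y|\leq2\vep\}$ and $\{|Q'|\leq2\vep\}$ respectively. Each of these is a union of at most $r+1$ intervals, and on every such interval $\tilde c$ has diameter at most $6\vep$. By the Landau--Kolmogorov inequality, its reparametrization there has all derivatives of orders $1,\dots,r+1$ bounded by $C_r\vep$. A further subdivision into $\lceil C_r\rceil$ equal parts finishes the proof.
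\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.moments}]
Short coordinate segments in a finite atlas are small curves. By Fubini's theorem, it suffices to estimate
$$
\mathcal I_n(c)=\int_{c^{-1}(U)}|(g^n\circ c)'(t)|^{1-s}\,dt
$$
uniformly over small regular curves $c$.

\emph{Coding.}
Fix a finite cover of $M$ by closed balls of radius $\vep$ with multiplicity at most $C_0=C_0(d)$. For $t\in c^{-1}(U)$, let $N_k$ be the least integer $N\geq0$ such that $|(g^i\circ c)'(t)|\leq2^N\vep$ for all $i\leq k$. Put $j_k=N_k-N_{k-1}$. Then $N_0=0$ and $0\leq j_k\leq\log_2L+1$, and
\begin{equation}\label{e.record}
2^{N_k-1}\vep<|(g^k\circ c)'(t)|\leq2^{N_k}\vep\qquad\text{whenever } j_k>0 .
\end{equation}
The \emph{code} of $t$ is the sequence $(w_k)_{k\geq1}$ defined as follows. If $j_k=0$, then $w_k=0$. Otherwise $w_k=(j_k,B_k)$, where $B_k$ is the first ball of the cover containing $g^k(c(t))$.

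We claim that the parameters with given $w_1,\dots,w_k$ are covered by at most $(2C_rL^{1/r})^k$ intervals of length at most $2^{-N_k}$, on each of which $g^k\circ c$ is small. This is clear for $k=0$. Consider an interval obtained at step $k-1$. If $j_k=0$, the reparametrized curve $g^k\circ c$ has speed at most $\vep$ at the relevant parameters, and we use the second set in Lemma~\ref{l.onestep}. If $j_k>0$, we use the first set. By~\eqref{e.record}, every new interval which contains a relevant parameter has length less than $2^{1-N_k}$, and we cut it in half. This proves the claim. Consequently
\begin{equation}\label{e.sum}
\mathcal I_n(c)\leq(2C_rL^{1/r})^n\sum_{w_1\dots w_n}2^{-s(j_1+\dots+j_n)},
\end{equation}
where the sum is over the initial words of codes.

\emph{Counting codes.}
Let $\Omega$ be the set of triples $(x,v,w)$, where $x\in U$, $v\in T_xM$ is a unit vector, and $w$ is a sequence of symbols with the following two properties:
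\begin{itemize}
\item $g^k(x)\in B_k$ whenever $w_k\neq0$;
\item $\big|\log_2|Dg^bv|-\log_2|Dg^av|-\sum_{a<k\leq b}j_k\big|\leq1$ whenever $a<b$, $w_a\neq0$ and $w_b\neq0$.
\end{itemize}
This set is compact, and it is forward invariant under
$$
(x,v,w)\mapsto\big(g(x),\,Dg\,v/|Dg\,v|,\,\text{shift}(w)\big).
$$
Its projection to the last coordinate is a subshift $Y$. By~\eqref{e.record}, $Y$ contains all codes of all our curves. By the variational principle, the exponential growth rate of the sum in~\eqref{e.sum}, taken over all words of $Y$, is the supremum of
\begin{equation}\label{e.pressure}
h(\nu)-s\log2\int j_1\,d\nu
\end{equation}
over the ergodic measures $\nu$ on $Y$.

If $\int j_1\,d\nu=0$, then $\nu$ sits on the zero sequence and~\eqref{e.pressure} vanishes. Otherwise, lift $\nu$ to an ergodic measure on $\Omega$, and project this to a $g$-ergodic measure $\mu_0$ on $A$. The average $\mu=\frac1m\int_0^m(\phi_t)_*\mu_0\,dt$ is ergodic for the flow, and $h_{\mu_0}(g)=mh_\mu$. Once $x$ is given, each symbol has at most $C_0(\log_2L+2)$ possible values. So
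$$
h(\nu)\leq mh_\mu+\log\big(C_0(\log_2L+2)\big).
$$
The second property defining $\Omega$ and the ergodic theorem show that $\frac{\log2}{m}\int j_1\,d\nu$ is a positive Lyapunov exponent of $\mu$. If $h_\mu>0$, it must be $\chi_\mu$, by Lemma~\ref{l.exponents}. Whether or not $h_\mu$ vanishes, we conclude that~\eqref{e.pressure} is at most $mP(s)+\log(C_0(\log_2L+2))$.

The upper limit in the statement is therefore at most
$$
P(s)+\frac1m\log\big(2C_rL^{1/r}C_0(\log_2L+2)\big).
$$
As $m\to\infty$ this tends to $P(s)+c_0/r$, and $r$ is arbitrary.
\end{proof}

\subsection{Proof of Proposition~\ref{p.upper2}}

\begin{proof}
Fix $r\geq2$ and $\eta>0$. Let $L\geq1$ now be a bound for $\|Df^{-1}\|$ on $M$. Take $\vep>0$ small in terms of $r$ and $f$, and such that $U$ contains the $\vep$-neighborhood of $A$ in $M$. The constants $c,C>0$ below do not depend on the scale $\rho$.

In each chart of a finite atlas, consider a grid of small mesh $\rho$. Let $Q$ be a cube of the grid which meets $A$. Its natural parametrization $\psi:[0,1]^4\to Q$ has derivatives $O(\rho)$. Let $n=n(Q)$ be the largest integer such that $f^{-k}(Q)$ has diameter at most $\vep$ for all $k\leq n$. These sets meet $A$, so they lie in $U$ and have volume $e^{2\gamma k}\vol(Q)$. Hence $n$ is finite, and
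\begin{equation}\label{e.time}
n\leq\frac2\gamma\log\frac1\rho+C .
\end{equation}

We claim that, for $k\leq n$,
$$
\|D^r(f^{-k}\circ\psi)\|\leq\vep(2L)^k\qquad\text{and}\qquad\|D^2(f^{-k}\circ\psi)\|\leq C_r\vep(2L)^{2k/r}.
$$
The first bound holds for $k=0$. Suppose it holds for some $k\leq n$. Restrict $f^{-k}\circ\psi$ to any subcube of side $(2L)^{-k/r}$, and rescale this subcube to $[0,1]^4$. The new map has $r$-th derivative at most $\vep$ and image of diameter at most $\vep$. By the Landau--Kolmogorov inequality, its derivatives of orders $1,\dots,r$ are at most $C_r\vep$. This gives the second bound for $k$. Its composition with $f^{-1}$ has $r$-th derivative at most $L\vep+O(\vep^2)\leq2L\vep$. This gives the first bound for $k+1$, and proves the claim.

Since $f^{-n-1}(Q)$ has diameter larger than $\vep$, we have $\|D(f^{-n}\circ\psi)\|\geq\vep/(2L)$ at some point. By the claim, this norm is at least $\vep/(4L)$ on a subcube of side $c(2L)^{-2n/r}$. So $\|Df^{-n}\|\geq c/\rho$ on a subset $Q'\subset Q$ with
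$$
\vol(Q')\geq c\rho^4(2L)^{-8n/r}.
$$

The relation $(f^n)^*\omega=e^{-\gamma n}\omega$ gives $\|(Df^n(x))^{-1}\|\leq Ce^{\gamma n}\|Df^n(x)\|$ for $x\in U$. Hence $Q'\subset f^n(E_n)$, where
$$
E_n=\{x\in U:\|Df^n(x)\|\geq c\,e^{-\gamma n}/\rho\}.
$$
By Markov's inequality, Proposition~\ref{p.moments} and the hypothesis $P(s)\leq(1+s)\gamma$,
$$
\vol(f^n(E_n))\leq Ce^{-2\gamma n}(\rho e^{\gamma n})^{1-s}e^{n(P(s)+\eta)}\leq C\rho^{1-s}e^{\eta n}.
$$
The number of cubes with $n(Q)=n$ is therefore at most $C\rho^{-3-s}e^{\eta n}(2L)^{8n/r}$. Summing over the range~\eqref{e.time}, we obtain
$$
\ubd A\leq3+s+\frac2\gamma\Big(\eta+\frac{8\log(2L)}{r}\Big).
$$
Let $\eta\to0$ and $r\to\infty$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{l.Lipschitz}\label{s.appendix}}

\subsection{Estimates on a Pesin block}

We use the Lyapunov charts of~\cite{LY85}, with a parameter $\vep$ much smaller than $\chi$ and $\gamma$. Their sizes and distortions change by a factor at most $e^\vep$ at each iterate, and they are uniformly controlled on $\Lambda$. In these charts, $f$ and $f^{-1}$ are $\vep$-close in the $C^1$ sense to diagonal maps whose rates are the Lyapunov exponents, up to $\vep$.

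There are $K_0$ and $\vep'=O(\vep)$ such that the following hold for all $x\in\Lambda$, $y\in W^s_{loc}(x)$ and $n\geq0$.
\begin{itemize}
\item[(1)] $|Df^nv|\leq K_0e^{(-\gamma+\vep')n}|v|$ for $v\in T_yW^s_{loc}(x)$.
\item[(2)] $|f^n(y)-f^n(y')|\leq K_0e^{(\chi+\vep')n}|y-y'|$ for every $y'\in M$.
\item[(3)] There is a unit covector $\zeta_y$ at $y$, independent of $n$, such that $|\zeta_y\circ Df^{-n}|\leq K_0e^{(-\chi+\vep')n}$.
\end{itemize}

Item (1) is part of the stable manifold theorem. For (2), note that $f$ is $e^{\chi+O(\vep)}$-Lipschitz in the charts. This gives the estimate as long as $e^{(\chi+O(\vep))n}|y-y'|$ is less than a small multiple of $e^{-\vep n}$, because until then the orbit of $y'$ stays in the charts. After that time, the right side of (2) exceeds the diameter of $M$, for suitable $K_0$ and $\vep'$.

For (3), consider in each chart the closed cone of covectors whose unstable coefficient dominates the sum of the others, in absolute value. The transposed derivatives preserve these cones and expand them by at least $e^{\chi-O(\vep)}$. We take $\zeta_y$ in the intersection of the cones pulled back to $y$.

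For $y\in W^u_{loc}(x)$ the same three statements hold, with $W^s_{loc}$, $f$, $\chi$, $\gamma$ replaced by $W^u_{loc}$, $f^{-1}$, $\chi+\gamma$, $\chi$ respectively.

\subsection{Comparing tangent spaces}

\begin{proof}[Proof of Lemma~\ref{l.Lipschitz}]
Extend covectors at $y$ to $\RR^d$ by the orthogonal projection $\Pi_y$ onto $T_yM$. Put $\mathcal A(y)=Df(y)\Pi_y$, which is a Lipschitz function of $y$.

Suppose that $y$ satisfies (2) and (3), and that a unit vector $v\in T_{y'}M$ satisfies the bound in (1). Put $\zeta_n=\zeta_y\circ Df^{-n}$, $v_n=Df^nv$ and $a_n=\zeta_n(v_n)$. Then $a_n\to0$, and
$$
|a_{n+1}-a_n|=\big|\zeta_{n+1}\big((\mathcal A(f^ny')-\mathcal A(f^ny))v_n\big)\big|\leq Ce^{(-\gamma+3\vep')n}|y-y'| .
$$
Summing over $n$, we get
\begin{equation}\label{e.covector}
|\zeta_y(v)|\leq C|y-y'| .
\end{equation}
The same argument for $f^{-1}$ proves~\eqref{e.covector} on unstable manifolds.

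Consider case (D). For stable manifolds, taking $y'=y$ shows that $\ker\zeta_y$ is the tangent plane at $y$. So~\eqref{e.covector} is the required estimate.

For unstable manifolds, the tangent line at $y$ lies in $\ker\zeta_y\cap\xi_y$. We claim that these two planes are uniformly transverse for $y$ near $x_0$. Indeed, any limit of $\zeta_y$ as $y\to x_0$ satisfies the backward version of (3) at $x_0$. It therefore vanishes on all Oseledets spaces at $x_0$ other than $E^{ss}(x_0)$. So it does not vanish on $E^{ss}(x_0)\subset\xi_{x_0}$, which proves the claim. Now a unit vector tangent to an unstable manifold at $y'$ is within $C|y-y'|$ of $\ker\zeta_y$, by~\eqref{e.covector}. It is also within $C|y-y'|$ of $\xi_y$, because it lies in $\xi_{y'}$. Hence it is within $C|y-y'|$ of the tangent line at $y$.

Consider case (F). Moving points and tangent vectors by the flow for a bounded time preserves (1)--(3), with a larger $K_0$. So we may assume that $y,y'\in\Sigma$. Since $X$ is bounded and invariant, (3) gives $\zeta_y(X(y))=0$. It follows that $\zeta_y(X(y'))=O(|y-y'|)$, and that the restriction of $\zeta_y$ to $T_y\Sigma$ has norm bounded below. A unit vector tangent to a projected manifold at $y'$ has the form $v+bX(y')$, where $v$ satisfies the bound in (1), and $|v|$ and $|b|$ are bounded. So it satisfies~\eqref{e.covector} as well. The argument of case (D) now applies inside $\Sigma$.
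\end{proof}

\end{document}
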